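# Resonant Delocalization and the Mobility Edge of the Quantum Random Energy Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenfunctions of the quantum random energy model $\Gamma T+U$ on $\{-1,1\}^N$ at energies $\varepsilon N$. The main result locates the mobility edge at $\varepsilon^2=s(|\varepsilon|/\Gamma)$, where $s$ is the entropy of the free paramagnet. Beyond this curve typical eigenfunctions sit on one spin configuration. Inside it their mean entropy is extensive, yet they occupy an exponentially small part of the energy shell. In a region bordering the whole curve we prove that they spread over $\exp(N(s-\varepsilon^2)+o(N))$ configurations. For $\Gamma\le1$ the results cover almost all eigenvalues at the given energy density. For $\Gamma>1$ they hold off an explicit set of narrow bands. The delocalization is caused by rare resonances between distant configurations.

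## 1 Introduction

### 1.1 The topic

This article concerns the random operator
$$H=\Gamma T+U\qquad\text{on }\ell^2(Q),\quad Q=\{-1,1\}^N,$$
where $T=\sum_j\sigma^x_j$ is the adjacency operator of the hypercube and the $U(x)$ are independent centered Gaussians of variance $N$. It is known as the quantum random energy model (QREM), and is a standard test case for many-body localization. Our main points are the following.

1. At energy densities $|\varepsilon|>\varepsilon_c(\Gamma)$, with $\varepsilon_c$ explicit, typical eigenfunctions are localized on a single site.
2. For $0<|\varepsilon|<\varepsilon_c(\Gamma)$ there is a *non-ergodic extended* phase.
3. On an interval below $\varepsilon_c(\Gamma)$ the fractal dimension of the eigenfunctions is computed exactly.

The guiding idea is that of Aizenman and Warzel [AW13]. A distant site resonates with a probability proportional to the *first* power of the tunneling amplitude. Localization is therefore decided by an $\ell^1$-sum, in which the exponential growth of the volume can beat the decay of the amplitude. Their proof uses the factorization of the Green function on a tree, which has no analog here.

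### 1.2 Earlier results and the questions answered here

A mobility edge for the QREM was predicted by Laumann, Pal and Scardicchio [LPS14]; see also [BLPS16]. A non-ergodic extended phase was proposed in [FFI19, B+21] and, for a closely related impurity band model, in [S+20]. The golden-rule count behind the exponent in point 3 comes from this literature, in particular from [S+20]. These works are heuristic or numerical, and the subject remains under study [MTB26].

The closest rigorous results are those of Manai and Warzel. They determined the free energy [MW20], and proved localization or delocalization of the eigenfunctions at the extremes of the spectrum [MW23]. We borrow from them the decoupling of sites with large potential and the concentration of $U$ on spectral subspaces of $T$. To our knowledge, neither the mobility edge nor a non-ergodic extended phase has been established before.

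Among related models, non-ergodic delocalization is known for the Rosenzweig–Porter ensemble [vSW19], where the hopping terms are independent. A mobility edge is known on trees of large degree [AL25]. Resonance arguments off trees appear in [ASW15, AW16]. Hypercubes are named in [AW13] as a possible future setting, but are not studied there.

## 2 Statement of the main results

### 2.1 The setup

Let $\mathcal B=\{\Gamma(N-2k)+1/\varepsilon:\ 0\le k\le N\}$. We call its points the *bands*. The assumptions are:

**A:** $\Gamma>0$ and $0<|\varepsilon|<\sqrt{2\ln2}$ are fixed.

**B:** $J=J_N$ is an interval of fixed positive length, at bounded distance from $\varepsilon N$.

**C:** $\operatorname{dist}(J,\mathcal B)\ge b$ for some fixed $b>0$.

The eigenvalues $E_i$ of $H$ are almost surely simple. Let $\psi_i$ be real normalized eigenfunctions, and $n_J$ the number of eigenvalues in $J$. A property holds for *typical* eigenfunctions if the fraction of $E_i\in J$ for which it fails tends to zero in probability as $N\to\infty$.

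With $h(r)=-r\ln r-(1-r)\ln(1-r)$, put
$$m=\min\{|\varepsilon|/\Gamma,1\},\qquad s=h\big(\tfrac{1-m}2\big),\qquad\gamma=\ln2-s,\qquad r_0=\tfrac12\big(1-\sqrt{1-m^2}\big),$$
$$A(r)=\int_0^{r\wedge r_0}\operatorname{arcosh}\frac{m}{2\sqrt{u(1-u)}}\,du,\qquad \ell(r)=\tfrac12h(r\wedge\tfrac12)-A(r).$$
Differentiation in $m$ gives $\partial_mA(r_0)=\frac12\operatorname{artanh}m$, so $A(r_0)=\gamma/2$. Since $\frac12h'(u)=\operatorname{arcosh}\frac1{2\sqrt{u(1-u)}}$ for $u\le\frac12$, the function $\ell$ increases from $\ell(0)=0$ to $\ell(\frac12)=s/2$, strictly if $m<1$.

The equation $\varepsilon^2=s$ has a unique positive solution $\varepsilon_c(\Gamma)$.

### 2.2 The mobility edge

**Theorem 2.1.** Assume A–C and $\varepsilon^2>s$. Then typical eigenfunctions satisfy $\max_x\psi(x)^2\ge1-C/N$, with a constant $C$.

**Theorem 2.2.** Assume A–C and $\varepsilon^2<s$. Define $r_*\in(0,\frac12)$ by $\ell(r_*)=\varepsilon^2/2$.

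1. The entropy $S(\psi)=-\sum_x\psi(x)^2\ln\psi(x)^2$ satisfies
$$\liminf_{N\to\infty}\frac{\mathbb E\sum_{E_i\in J}S(\psi_i)}{N\,\mathbb E\,n_J}\ \ge\ \frac{s-\varepsilon^2}2>0 .$$
2. For every $\delta>0$, a typical eigenfunction has mass $1-o(1)$ on a set of at most $e^{N(\ln2-h(r_*)+\delta)}$ sites.

The energy shell has $e^{N(\ln2-\varepsilon^2/2)+o(N)}$ sites, and $h(r_*)=\varepsilon^2+2A(r_*)$. Part 2 therefore expresses non-ergodicity.

### 2.3 The size of the extended states

**Theorem 2.3.** Assume A–C and $h(r_0)-\gamma<\varepsilon^2<s$. Then for every $\delta>0$, a typical eigenfunction has mass $1-o(1)$ on the sites where
$$e^{-N(s-\varepsilon^2+\delta)}\le\psi(x)^2\le e^{-N(s-\varepsilon^2-\delta)} .$$

For $m<1$ one has $h(r_0)-\gamma<s$. So for every $\Gamma$ the theorem applies on an interval with right endpoint $\varepsilon_c(\Gamma)$.

**Corollary 2.4.** If $\gamma>\varepsilon^2/2$, in particular whenever $\Gamma\le1$, the three theorems hold without Assumption C.

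### 2.4 Further comments

1. For $\varepsilon^2\le h(r_0)-\gamma$ we do not determine the exponent, and our lower bound there concerns only the mean entropy. This region lies within $|\varepsilon|<0.38$.
2. We make no claim at $\varepsilon=0$ or $|\varepsilon|=\varepsilon_c$, nor about eigenvalues at the bands when $\gamma\le\varepsilon^2/2$.

## 3 Basic properties of the Green function on the hypercube

### 3.1 Notation

Conjugation by the parity of $x$ reverses the sign of $T$, so we may take $\varepsilon>0$. We may also assume $b<\min\{1,\Gamma/2\}$ and, after subdividing, $|J|\le b/8$. Let $\varrho$ be the density of $U(x)$, and put
$$E_0=\varepsilon N,\qquad q=\varrho(E_0)=e^{-N\varepsilon^2/2+o(N)},\qquad M=2^Nq .$$

From now on $E$ is a *random* energy, uniform in $J$ and independent of the potential. The symbols $\mathbb P,\mathbb E$ include it. "Whp" means with probability tending to one, and $a\lesssim a'$ means $a\le e^{o(N)}a'$. We write $d(x,y)$ for the Hamming distance and $\langle f,g\rangle=\sum_xf(x)g(x)$.

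For $z=E+i\eta$ and $G=(H-z)^{-1}$, define
$$G(x,x)=\frac1{U(x)-\Sigma_x},\qquad\varphi_x=\frac{G\delta_x}{G(x,x)},\qquad Y_x=\|\varphi_x\|^2,\qquad\zeta_x=\|G\delta_x\| .$$
Unless stated otherwise, $\eta=0$. The quantities $\Sigma_x,\varphi_x,Y_x$ do not depend on $U(x)$. One has $Y_x\ge1$, $\operatorname{Im}\Sigma_x=\eta Y_x$ and $\Sigma_x'(E)=Y_x(E)$. If $G^{(v)}$ is the Green function with the site $v\neq x$ deleted, then
$$G\delta_x=G^{(v)}\delta_x+G(x,v)\,\varphi_v,\qquad G(x,v)=\frac{\varphi_v(x)}{U(v)-\Sigma_v}.\tag{3.1}$$

By the Schur test, the block of $T$ between the spheres of radii $j$ and $j+1$ about a site has norm at most $\lambda_j=\sqrt{(j+1)(N-j)}$.

### 3.2 Energy averages and short distances

Let $D$ be the closed disc of radius $b/4$ about the midpoint of $J$. For a vector $f(z)$ analytic on $D$, let $[f]^2$ be the mean of $\|f\|^2$ over $\partial D$.

**Lemma 3.1.** For every self-adjoint $H$, $0<\sigma<1$ and $0<\eta\le1/N$,
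$$\int_J|\langle f,Gg\rangle(E)|^\sigma dE\le C_\sigma[f]^\sigma[g]^\sigma,\qquad\int_J\eta\|(Gg)(E+i\eta)\|^2dE\le C[g]^2,$$
$$\sum_{E_i\in J}|\langle f(E_i),\psi_i\rangle|^2\le C[f]^2 .$$

*Proof.* For constant vectors these follow, respectively, from the weak-$L^1$ bound for Stieltjes transforms, the spectral theorem, and Bessel's inequality. In general, expand about the center of $D$. At the points in question the $n$-th Taylor term of $f$ has norm at most $2^{-n}[f]$, so the bounds can be summed. ∎

The next lemma does not use Assumption C.

**Lemma 3.2.** There are $c,C,r_1>0$ and a function $\omega$, with $\omega(r)\to0$ as $r\to0$, such that for fixed $x$ and $0<r\le r_1$ the following hold with probability at least $1-e^{-cN}$:

1. $|\Sigma_x-E_0|\le C$;
2. $C^{-1}\le N|G(v,v)|\le C$ and $|G(x,v)|\ge e^{-\omega(r)N}$ whenever $d(x,v)\le rN$.

Moreover, $\Sigma_x-E\to-\Gamma^2/\varepsilon$ in probability.

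*Proof.* Let $B$ be the ball of radius $r'N$ about $x$, and let $H^B,G^B$ refer to the restriction to $B$. For small $r'$, we have $|U|\le E_0/8$ on $B$ and $\|H^B\|\le E_0/4$, except with exponentially small probability. The Neumann series then gives $\|G^B\|\le C/N$ and $|G^B(v,v)|\ge c/N$ on $D$. It also gives $c_1>0$ such that
$$f_v:=\Gamma1_{B^c}TG^B\delta_v\quad\text{satisfies}\quad[f_v]\le e^{-2c_1N}\quad\text{if }d(x,v)\le r'N/2 .$$
Now $G(v,v')-G^B(v,v')=\langle f_v,Gf_{v'}\rangle$. By Lemma 3.1 this is at most $e^{-2c_1N}$ in modulus, except with probability $Ce^{-c_1N}$. For small $r_1$ a union bound covers all pairs within distance $r_1N$ of $x$.

The path expansion of $-G^B(x,v;E)$ has positive terms. With $d=d(x,v)$, the $d!$ shortest paths contribute at least $d!\,\Gamma^d(2E_0)^{-d-1}$. This proves 2, after decreasing $r_1$ if necessary.

Up to an exponentially small error, $\Sigma_x-E$ equals $\Gamma^2\langle T\delta_x,G^{B\setminus x}T\delta_x\rangle$, which is bounded. For the last claim insert $G^{B\setminus x}=(G^{B\setminus x}H^{B\setminus x}-1)/E$, and note that $\mathbb E\|H^{B\setminus x}T\delta_x\|^2=O(N^2)$. ∎

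### 3.3 The non-resonant background

Call $\mathcal R=\{x:|U(x)-E_0|\le N^{3/4}\}$ the resonant set. Let $W$ equal $U$ off $\mathcal R$. On $\mathcal R$, draw $W$ afresh from the law of $U(x)$ conditioned on $x\notin\mathcal R$. Then $W$ is an iid field, independent of $(\mathcal R,U|_{\mathcal R})$. Put
$$V=U-W,\qquad t(z)=(\Gamma T+W-z)^{-1},\qquad t_x=t\delta_x ,$$
so that $G=t-GVt=t-tVG$. On the resonant range of values, $\varrho$ is bounded by a number $q'\lesssim q$.

Let $\mathcal D=\{z:|z-E_0|<C_0,\ \operatorname{dist}(z,\mathcal B)>b/2\}$ with $C_0$ large. This domain is connected and contains $D$. Let $P'$ be the spectral projection onto $\{|\Gamma T-E_0|\le N^{3/4}\}$. Its rank is $\lesssim e^{Ns}$.

**Proposition 3.3.** There are an event $\mathcal W$ for $W$, invariant under the symmetries of $Q$ and of probability at least $1-e^{-3N}$, and a function $F(n)=NA(n/N)+o(N)$, with the following properties. On $\mathcal W$ we have $|W|\le N^2$ and, uniformly for $z$ within distance $b/4$ of $\mathcal D$:

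1. $\|t(z)-(\Gamma T+1/\varepsilon-z)^{-1}\|=o(1)$;
2. $\|e^{F_x}t(z)e^{-F_x}\|\le CN$ for all $x$, where $F_x=F(d(x,\cdot))$.

Furthermore, with probability at least $1-e^{-3N}$:

3. every eigenfunction of $H$ with $|E_i-E_0|\le C_0$ satisfies $\|1_{\mathcal R^c}\psi_i\|\le\|P'\psi_i\|+o(1)$.

The proof is in Appendix A. Expectations involving $t$ are henceforth restricted to $\mathcal W$. Events of probability $e^{-3N}$ contribute $o(1)$ to expected numbers of eigenvalues, and are discarded without comment. We write $\mathbb E_W$ for the expectation given $W$.

Let $\hat t(x,y)=\sup_{\mathcal D}|t(x,y)|$. Part 2, the mean value inequality in $z$, and the Cauchy–Schwarz inequality on each sphere give
$$\sum_{y:\,d(x,y)\ge rN}\hat t(x,y)^2\lesssim e^{-2NA(r)},\qquad\sum_{y:\,d(x,y)\le rN}\hat t(x,y)\lesssim e^{N\ell(r)}.\tag{3.2}$$
If $f(z)$ depends only on $W$, then by independence
$$\mathbb E_W[Vf]^2+\mathbb E_W[1_{\mathcal R}f]^2\lesssim q\,[f]^2.\tag{3.3}$$
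For $E_i\in J$ we have $\psi_i=-t(E_i)V\psi_i$. Applying Lemma 3.1 and (3.3) to each row of a deterministic matrix $L$ yields
$$\mathbb E\sum_{E_i\in J}\|L\psi_i\|^2\lesssim q\,\|L\|_{HS}^2.\tag{3.4}$$

Finally, let $G^{[y]}$ be the Green function with $V(y)$ set to zero. For $y\in\mathcal R$,
$$V(y)\,G\delta_y=\frac{G^{[y]}\delta_y}{V(y)^{-1}+G^{[y]}(y,y)}.\tag{3.5}$$
Given $W$, the matrix $G^{[y]}$ has the law of $G$ conditioned on $y\notin\mathcal R$. Hence replacing $G$ by $G^{[y]}$ at most doubles the expectation of a nonnegative function.

### 3.4 From the Green function to the eigenfunctions

**Lemma 3.4.** Let $\Theta_x\in[0,1]$ be a function of the energy and of $(U(y))_{y\ne x}$, covariant under the translations of $Q$. Then
$$\mathbb E\sum_{E_i\in J}\sum_x\psi_i(x)^2\,\Theta_x(E_i)=e^{\Gamma^2}2^N|J|\ \mathbb E\big[\varrho(E)\Theta_x(E)\big]+o(M).\tag{3.6}$$
In the nonzero terms on the left, $U(x)=\Sigma_x(E_i)$, $\psi_i=\psi_i(x)\varphi_x(E_i)$ and $\psi_i(x)^2=1/Y_x(E_i)$.

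*Proof.* The last sentence is rank-one perturbation theory. For the terms with $x\in\mathcal R$, substitute $U(x)=\Sigma_x(E)$; this is spectral averaging [SW86]. Their sum equals
$$2^N|J|\ \mathbb E\big[\varrho(\Sigma_x)\,\Theta_x;\ |\Sigma_x-E_0|\le N^{3/4}\big].$$
By Lemma 3.2 and $q'\lesssim q$, this is the right side of (3.6).

By Proposition 3.3(3), the terms with $x\notin\mathcal R$ add up to at most $2\,\mathbb E\sum_{E_i\in J}\|P'\psi_i\|^2+o(\mathbb En_J)$. The first summand is $\lesssim qe^{Ns}$ by (3.4), hence $o(M)$. Taking $\Theta=1$ shows that $\mathbb En_J=O(M)$, and the claim follows. ∎

Note that $\varrho(E)/q$ is bounded above and below on $J$.

The next lemma is our first count of resonances. Interlacing replaces the second-moment estimate of [AW13].

**Lemma 3.5.** For $1\le\lambda\le N$, we have $\mathbb P\big(\operatorname{dist}(E,\operatorname{spec}H)>\lambda/M\big)\le C/\lambda+o(1)$.

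*Proof.* Fix an interval $I$ of length $2\lambda/M$ centered in $J$. Let $n_I^v$ be the number of eigenvalues in $I$ after $U(v)$ is resampled. By interlacing, $n_I^v=0$ implies $n_I\le1$. Spectral averaging gives
$$1\ \ge\ \sum_v\mathbb E\Big[\sum_{E_i\in I}\psi_i(v)^2;\ n_I^v=0\Big]=\sum_v\int_I\mathbb E\big[\varrho(\Sigma_v(E'));\ n_I=0\big]\,dE' .$$
Here $\varrho(\Sigma_v)\ge cq$ unless Lemma 3.2(1) fails. Average over the center of $I$. ∎

In particular, $n_J\ge cM/\lambda$ with probability $1-O(1/\lambda)-o(1)$. So a property is typical once the expected number of exceptions is $o(M)$. We then say that it holds for *almost all* eigenfunctions.

By Lemma 3.4, if an event for the site $x$ does not involve $U(x)$ and holds whp, then almost all $\psi_i$ have mass $1-o(1)$ on the sites where it holds at the energy $E_i$. The converse is also true.

## 4 Localization and non-ergodicity

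### 4.1 The subcritical distances

Call $r\in(0,1]$ *subcritical* if $\ell(r)<\varepsilon^2/2$. For such $r$, split $t_x=t_x^<+t_x^>$ according to whether $d(x,\cdot)\le rN$. Then
$$G\delta_x=t_x-u_x^<-u_x^>,\qquad u_x^<=GVt_x^<,\quad u_x^>=GVt_x^> .$$
By Lemma 3.1, (3.2) and (3.3), for $0<\eta\le1/N$,
$$\mathbb E_W\|u_x^>\|^2\lesssim q\,e^{-2NA(r)}/\eta.\tag{4.1}$$
The other term is treated by fractional moments [AM93].

**Lemma 4.1.** For subcritical $r$ there are $c>0$ and $\sigma_0<1$ with the following property. For $\sigma\in(\sigma_0,1)$, large $N$, $0\le\eta\le1/N$ and any deterministic seminorm $|\cdot|_*$,
$$\max_x\mathbb E_W|u_x^<|_*^\sigma\le e^{-cN}\max_x\mathbb E_W\big(|t_x|_*^\sigma+|u_x^>|_*^\sigma\big).$$

*Proof.* The quantity $X=\max_x\mathbb E_W|G\delta_x|_*^\sigma$ is finite by Lemma 3.1. On $\{y\in\mathcal R\}$ the variable $1/V(y)$ has total mass and density at most $CN^4q'$. Integrating it out in (3.5) gives $\mathbb E_W|V(y)G\delta_y|_*^\sigma\lesssim qX$. Hence, by (3.2) and Hölder's inequality,
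$$\mathbb E_W|u_x^<|_*^\sigma\lesssim qX\sum_{d(x,y)\le rN}\hat t(x,y)^\sigma\lesssim q\,2^{N(1-\sigma)}e^{N\ell(r)}X .$$
For $\sigma$ near 1 this is at most $\frac12e^{-cN}X$. Consequently $X\le2\max_x\mathbb E_W(|t_x|_*^\sigma+|u_x^>|_*^\sigma)$, which proves the lemma. ∎

**Lemma 4.2.** Whp $Y_x(E+i\eta)\le1+C/N$ in each of the following cases:

1. $\varepsilon^2>s$ and $\eta=0$;
2. $r$ is subcritical and $e^{\delta N}qe^{-2NA(r)}\le\eta\le1/N$ for some $\delta>0$.

*Proof.* In the first case $r=1$ is subcritical, and $u_x^>=0$. In the second case use (4.1). Either way, Lemma 4.1 shows that $\|G\delta_x-t_x\|$ is exponentially small whp.

The ball $B$ in the proof of Lemma 3.2 avoids $\mathcal R$ whp, and then $t_x-G^B\delta_x=-tf_x$ is exponentially small as well. It remains to note that $|G^B(x,x)|\ge c/N$ and
$$\|G^B\delta_x\|^2/|G^B(x,x)|^2=1+\Gamma^2\|G^{B\setminus x}T\delta_x\|^2\le1+C/N .\qquad∎$$

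*Proof of Theorem 2.1.* Combine Lemma 4.2(1) with Lemma 3.4. ∎

### 4.2 The sites that carry an eigenfunction

For the rest of the paper, except in Section 6.4 and Appendix A, we assume $\varepsilon^2<s$.

Fix a subcritical $r$ and a small $\delta>0$. Partition $J$ into intervals $I$ of equal length $w$, where $w$ lies between $e^{\delta N}qe^{-2NA(r)}$ and twice that value. With $z_I$ equal to the midpoint of $I$ plus $iw$, define
$$K_I=w\operatorname{Im}G(z_I),\qquad\Omega_I=\{x\in\mathcal R:K_I(x,x)\ge N^{-3}\}.$$

**Lemma 4.3.** Almost all $\psi_i$ have mass $1-o(1)$ on $\Omega_I$, where $I$ is the interval containing $E_i$.

*Proof.* Let $I$ be the interval containing $E$. By Lemma 4.2(2) and Harnack's inequality, $w\le\operatorname{Im}\Sigma_x(z_I)\le Cw$ whp.

The rational function $\Sigma_x$ preserves the upper half-plane and the real axis. It therefore maps the harmonic measure of $z_I$ to that of $\Sigma_x(z_I)$. The uniform distribution on $I$ is bounded by a constant times the former measure. Thus $|\Sigma_x(E)-\Sigma_x(z_I)|\le Nw$ whp.

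When $U(x)=\Sigma_x(E)$, this gives
$$K_I(x,x)=\frac{w\operatorname{Im}\Sigma_x(z_I)}{|\Sigma_x(E)-\Sigma_x(z_I)|^2}\ge N^{-2},$$
and $x\in\mathcal R$ by Lemma 3.2(1). Apply Lemma 3.4. ∎

The sets $\Omega_I$ are not independent samples of $Q$, but they obey similar upper bounds.

**Lemma 4.4.** Let $\mathcal S$ be a deterministic family of subsets of $Q$. With probability at least $1-e^{-4N}$, for all $I$ and all $\Lambda\in\mathcal S$,
$$|\Omega_I\cap\Lambda|\le CN^3\big(q'w|\Lambda|+N+\ln|\mathcal S|\big).$$

*Proof.* We use the determinant bound of [GV07, BHS07]. If the potentials on a set $X$ are independent with densities at most $q'$, and the rest of the operator is fixed, then $\mathbb E\det(\operatorname{Im}G(z)|_X)\le(\pi q')^{|X|}$.

Conditioning on $X\subset\mathcal R$ gives $\mathbb E[\det K_I|_X;\,X\subset\mathcal R]\le(\pi q'w)^{|X|}$. Since $0\le K_I\le1$, the trace $Z$ of $K_I|_{\Lambda\cap\mathcal R}$ satisfies
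$$\mathbb E\,2^Z\le\mathbb E\det(1+K_I|_{\Lambda\cap\mathcal R})=\sum_{X\subset\Lambda}\mathbb E[\det K_I|_X;\,X\subset\mathcal R]\le e^{\pi q'w|\Lambda|}.$$
Now use $|\Omega_I\cap\Lambda|\le N^3Z$, Markov's inequality, and a union bound over $\mathcal S$ and the at most $5^N$ intervals. ∎

*Proof of Theorem 2.2(2).* Taking $\Lambda=Q$ gives
$$|\Omega_I|\lesssim Mw\lesssim e^{N(\ln2-\varepsilon^2-2A(r)+\delta)}.\tag{4.2}$$
As $r\uparrow r_*$, the sum $\varepsilon^2+2A(r)$ tends to $h(r_*)$. Lemma 4.3 completes the proof. ∎

The sites of $\Omega_I$ with $\psi_i(x)^2<e^{-\delta N}/(Mw)$ carry mass $o(1)$. By Lemma 3.4, it follows that
$$Y_x\le e^{\delta N}Mw\qquad\text{whp}.\tag{4.3}$$
In particular, $Y_x\le e^{-c_2N}M$ whp for some $c_2>0$.

## 5 Resonances between distant configurations

### 5.1 Heuristics

Most sites lie at distance about $N/2$ from $x$. There the tunneling amplitude should be of order
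$$\tau:=2^{-N}e^{Ns/2}.$$
Each such site resonates with $x$ with probability about $q\tau$. The mean number of resonances is thus $M\tau\approx e^{N(s-\varepsilon^2)/2}$, which crosses one at $\varepsilon_c$. The next two subsections prove the two halves of this picture.

### 5.2 Lower bound on the tunneling amplitude

**Proposition 5.1.** There is a distance $d_1=N/2+o(N)$ with the following property. Let $d(x,v)=d_1$, and let $\kappa$ be the matrix $\kappa(y,y')=1_{\{d(y,y')=d_1\}}$. Then for every $\delta>0$, whp,
$$|(\kappa t)(x,x;E)|\ge e^{N(s/2-\delta)},\qquad|G(x,v;E+i/N)|\ge e^{-\delta N}\tau .$$

*Proof.* Let $P_j$ be the projection onto $\{T=N-2j\}$. Let $k$ index the band closest to $E_0$, and let $\mathcal C\subset\mathcal D$ be the circle of radius $\Gamma$ about that band. Then $p:=P_k(x,x)=e^{-N\gamma+o(N)}$.

By Proposition 3.3(1), the spectral projection $\Pi=-\frac1{2\pi i}\oint_{\mathcal C}t(z)\,dz$ satisfies $\|\Pi-P_k\|=o(1)$. The two projections thus have the same rank, and $\mathbb E\|(\Pi-P_k)\delta_x\|^2=o(p)$ by symmetry.

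*Choice of $d_1$.* Put
$$a_d=p^{-1}\sum_{d(x,y)=d}P_k(x,y)^2,\qquad b_d=p^{-1}\sum_{d(x,y)=d}\mathbb E\,(\Pi-P_k)(x,y)^2 .$$
Then $\sum a_d=1$ and $\beta:=\sum_d(b_d+N^{-2})\to0$.

The normalized vectors $P_j\delta_x$ form a basis of the functions that are radial about $x$. In this basis, multiplication by $N-2d(x,\cdot)$ is the Jacobi matrix with zero diagonal and off-diagonal entries $\lambda_j$. Computing moments shows that, under the weights $a_d$, the variable $1-2d/N$ converges to the arcsine law on $[-\sqrt{1-m^2},\sqrt{1-m^2}]$.

Hence some window $|d-N/2|=o(N)$ has weight at least $\sqrt\beta$. It contains a $d_1$ with $a_{d_1}\ge\beta^{-1/2}(b_{d_1}+N^{-2})$.

For this distance $|P_k(x,v)|\gtrsim\tau$. Both $\Pi(x,v)/P_k(x,v)$ and its average over the sphere tend to 1 in probability. So whp
$$\max_{\mathcal C}|t(x,v)|\gtrsim\tau,\qquad\max_{\mathcal C}|(\kappa t)(x,x)|\gtrsim e^{Ns/2}.\tag{5.1}$$

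*From $\mathcal C$ to $J$.* By (3.2) and symmetry, there are matching upper bounds on all of $\mathcal D$:
$$\mathbb E\,\hat t(x,v)\lesssim\tau,\qquad\sup_{\mathcal D}|(\kappa t)(x,x)|\lesssim e^{Ns/2}.$$
We apply the two-constants theorem. Suppose an analytic function is bounded by 1 on $\mathcal D$, and by $e^{-\delta N}$ on a subset of $J+i\eta$ of measure at least $\alpha$, where $0\le\eta\le1/N$. Then it is bounded by $e^{-c(\alpha)\delta N}$ on $\mathcal C$, with $c(\alpha)>0$. For each fixed $\alpha>0$ this would contradict (5.1). We obtain the first claim, and the second with $t$ in place of $G$.

*From $t$ to $G$.* At $\eta=1/N$ we have $\operatorname{Im}G^{[y]}(y,y)=\eta\|G^{[y]}\delta_y\|^2\ge N^{-6}$. By (3.5), therefore, $\mathbb E_W|V(y)G(x,y)|^2\lesssim q\,\mathbb E_W|G(x,y)|^2$. Using $G-t=-tVG$ and Proposition 3.3(2), we find
$$X:=\mathbb E_W\|e^{F_x}(G-t)\delta_x\|^2\lesssim q\,\mathbb E_W\|e^{F_x}G\delta_x\|^2\lesssim q(1+X).$$
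Thus $X\lesssim q$, and by symmetry $\mathbb E|(G-t)(x,v)|^2\lesssim q\,e^{-N\gamma}2^{-N}=q\tau^2$. For small $\delta$ this error is negligible. ∎

### 5.3 The number of resonant sites

**Lemma 5.2.** Let $d(x,v)=d_1$ and $\delta>0$. Then whp $\sqrt{Y_xY_v}\ge\frac12e^{-\delta N}M\,|G(x,v;E)|$.

*Proof.* We may take $\delta<c_2$. The quantities
$$g=|\varphi_v(x)|,\qquad a=\|G^{(v)}\delta_x\|,\qquad\theta=\min\{1,\,g\sqrt{Y_v}/a\}$$
do not depend on $U(v)$. On the resonance event $|U(v)-\Sigma_v|\le\theta$, (3.1) gives $\zeta_x\le2|G(x,v)|\sqrt{Y_v}$. If $|\Sigma_v-E_0|\le C$, this event has conditional probability at least $cq\theta$.

Since $\sum_yG(x,y)^2=\zeta_x^2$, symmetry gives
$$\binom N{d_1}^{-1}\ \ge\ \mathbb E\,\frac{G(x,v)^2}{\zeta_x^2}\ \ge\ \frac{cq}4\,\mathbb E\Big[\frac\theta{Y_v};\ |\Sigma_v-E_0|\le C\Big].$$
Hence $\theta\le e^{\delta N}Y_v/M$ whp, and this is less than $\frac12$ by (4.3).

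Whp also $|G(x,x)|,|G(v,v)|\le1$. Then $|G(x,v)|\le g$, and (3.1) gives $a\le\sqrt{Y_x}+g\sqrt{Y_v}\le\sqrt{Y_x}+a/2$. Insert $a\le2\sqrt{Y_x}$ into $g\sqrt{Y_v}/a\le e^{\delta N}Y_v/M$. ∎

*Proof of Theorem 2.2(1).* Write $f(z)=G(x,v;z)$. Let $\mathcal E\subset J$ be the set of energies where $|f(E+i/N)|\ge e^{-\delta N}\tau$, and let $\chi\le1$ be the Poisson integral of $1_{\mathcal E}$ at height $1/N$. By Proposition 5.1, $\int_J(1-\chi)\to0$ in probability.

The function $\ln|f|$ is bounded above by the Poisson integral of its boundary values. Also $\int_{\mathbb R}\ln^+|f|\le C$, by the weak-$L^1$ bound. Integrating the Poisson inequality over $\mathcal E$ yields
$$\int\chi\,\ln^+\frac1{|f|}\le|J|\ln\frac{e^{\delta N}}\tau+C .$$
Therefore
$$\mathbb E\min\Big\{\ln^+\frac1{|f(E)|},N\Big\}\le\ln\frac1\tau+\delta N+o(N).$$
We have $1\le Y_x,Y_v\le M\le e^N$ whp. Lemma 5.2 now gives
$$\mathbb E\min\{\ln Y_x,N\}\ge\ln(M\tau)-2\delta N-o(N).$$
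The same holds on every subinterval of $J$ of fixed length, and hence also when $E$ is weighted by $\varrho(E)$. Apply Lemma 3.4 with $\Theta_x=\min\{N^{-1}\ln Y_x,1\}$, and let $\delta\downarrow0$. ∎

## 6 The exact exponent

Until Section 6.4 we work under the hypotheses of Theorem 2.3. They say that $r_0$ is subcritical. We take $r=r_0$ in Section 4 and put $\Delta=s-\varepsilon^2$. Then $Mw\lesssim e^{N(\Delta+\delta)}$, so (4.3) is the required upper bound on $Y_x$. It remains to prove the lower bound.

### 6.1 Relative tightness

As in [AW13], the quantity of interest cannot be much larger at one site than at the sites which tunnel to it.

**Lemma 6.1.** For $0<\rho\le r_1$, whp
$$\zeta_x\ge e^{-N(\omega(\rho)+3h(\rho))}\max_{d(x,v)\le\rho N}\zeta_v .$$

*Proof.* Fix $v\neq x$, and put $u=U(v)-\Sigma_v$ and $g=\varphi_v(x)$. Projecting (3.1) onto $\varphi_v$ gives $\zeta_x\ge\sqrt{Y_v}\,|\alpha+g/u|$, where $\alpha$ does not depend on $U(v)$.

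Suppose $|u|\le CN$. If $|\alpha|\le|g|/(2CN)$, then $|\alpha+g/u|\ge|g|/(2CN)$. Otherwise $|\alpha+g/u|\ge|g|\,|u+g/\alpha|/(2C^2N^2)$. Since $\varrho\le1$, for $0<\xi<1$ we obtain
$$\mathbb P\big(\zeta_x<\xi N^{-3}|g|\sqrt{Y_v},\ |u|\le CN\big)\le\xi .$$
Take $\xi=e^{-2Nh(\rho)}$ and sum over the ball. By Lemma 3.2(2), whp all its sites satisfy $|u|\le CN$ and
$$|g|\sqrt{Y_v}=\frac{|G(x,v)|\,\zeta_v}{G(v,v)^2}\ge e^{-\omega(\rho)N}\zeta_v .\qquad∎$$

### 6.2 A conditional proof

The key step is the following bound.

**Proposition 6.2.** For every $\delta>0$, almost all eigenfunctions satisfy $\|\psi\|_1\ge e^{N(s/2-\delta)}$.

*Proof of Theorem 2.3, given Proposition 6.2.* Let $\delta$ be small, and let $\lambda\to\infty$ slowly. By Lemma 3.5, whp there is an eigenvalue $E_i\in J$ within $\lambda/M$ of $E$. The expected number of exceptions to Proposition 6.2 is $o(M)$, so whp $\|\psi_i\|_1\ge e^{N(s-\delta)/2}$.

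At $z=E+i/M$ we have $\zeta_v(z)\ge M|\psi_i(v)|/(\lambda+1)$. Thus whp
$$2^{-N}\sum_v\zeta_v(z)\ge a:=e^{N(\Delta/2-\delta)}.\tag{6.1}$$

Next we show that this average is not carried by too few sites. We have $\zeta_v(z)\le C+\|u_v^<\|+\|u_v^>\|$, and $\mathbb E\|u_v^>\|^2\lesssim e^{N\Delta}$ by (4.1). Since $\|u_v^<\|\le3^N$, Lemma 4.1 with $\sigma$ close to 1 gives $\mathbb E\|u_v^<\|\le e^{N(\Delta-c)/2}$, with $c$ independent of $\delta$.

So whp the average of $C+\|u_v^<\|$ is at most $a/4$, and the average of $\|u_v^>\|^2$ is at most $e^{N(\Delta+\delta)}$. For $\mathcal G=\{v:\zeta_v(z)\ge a/2\}$, (6.1) then gives
$$2^{-N}\sum_{v\in\mathcal G}\|u_v^>\|\ge a/4 .$$
By the Cauchy–Schwarz inequality, $|\mathcal G|\ge e^{-4\delta N}2^N$.

The bounded-differences inequality, applied to $d(\cdot,\mathcal G)$, shows that all but $o(2^N)$ sites lie within $2\sqrt\delta N$ of $\mathcal G$. By symmetry, the fixed site $x$ does so whp. Since $\zeta_v(E)\ge\zeta_v(z)$, Lemma 6.1 gives, whp,
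$$\sqrt{Y_x}\ge\zeta_x\ge\tfrac12\exp N\big(\tfrac\Delta2-\delta-\omega(2\sqrt\delta)-3h(2\sqrt\delta)\big).$$
Together with (4.3), this proves that $N^{-1}\ln Y_x\to\Delta$ in probability. Lemma 3.4 gives the theorem. ∎

### 6.3 The $\ell^1$-norm of the eigenfunctions

We use a sampling inequality, proved in Appendix B.

**Lemma 6.3.** With probability at least $1-e^{-3N}$, for all $I$ and all real $\psi$,
$$\sum_{x\in\Omega_I}|(\kappa\psi)(x)|^2\lesssim qw\,\|\kappa\psi\|^2+\|\psi\|_1^2 .$$

*Proof of Proposition 6.2.* Fix $x$, put $f=\kappa\delta_x$, and consider the seminorm $|\langle f,\cdot\rangle|$ at $\eta=0$. By (3.2), $|\langle f,t_y\rangle|\lesssim e^{Ns/2}$ for all $y$. Furthermore,
$$\langle f,u_y^>\rangle=\langle1_{\mathcal R}tf,Vt_y^>\rangle-\langle Vtf,GVt_y^>\rangle .$$
So Lemma 3.1, (3.2) and (3.3) give
$$\mathbb E_W|\langle f,u_y^>\rangle|^\sigma\lesssim\big(q\,2^{N/2}e^{-N\gamma/2}\big)^\sigma=\big(qe^{Ns/2}\big)^\sigma .$$
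By Lemma 4.1, whp $|(\kappa G-\kappa t)(x,x)|\le e^{N(s/2-c)}$ for some $c>0$.

Proposition 5.1 now implies that $|(\kappa\varphi_x)(x)|\ge e^{N(s/2-\delta)}$ whp. This event does not involve $U(x)$. By Lemmas 3.4 and 4.3, almost all $\psi_i$ have at least half of their mass on sites of $\Omega_I$ where $|(\kappa\psi_i)(x)|\ge e^{N(s/2-\delta)}|\psi_i(x)|$.

On the other hand, (3.4) and $\|\kappa\|_{HS}^2\le4^N$ show that $\|\kappa\psi_i\|^2\le e^{\delta N}2^N$ for almost all $i$. Lemma 6.3 then yields
$$e^{N(s-2\delta)}\lesssim e^{\delta N}Mw+\|\psi_i\|_1^2\lesssim e^{N(s-\varepsilon^2+2\delta)}+\|\psi_i\|_1^2 .$$
For $4\delta<\varepsilon^2$ the first term on the right is negligible. As $\delta$ is arbitrary, the proposition follows. ∎

### 6.4 Removing Assumption C

*Proof of Corollary 2.4.* Let $J'$ satisfy Assumption B. The treatment of the terms $x\in\mathcal R$ in Lemma 3.4 did not use Assumption C. With Proposition 3.3(3) it gives
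$$(1-o(1))\,\mathbb En_{J'}\le CM|J'|+o(M)+2\operatorname{rank}P' .$$
If $\gamma>\varepsilon^2/2$, then $\operatorname{rank}P'=o(M)$. The expected number of eigenvalues in $J$ within distance $b$ of $\mathcal B$ is therefore at most $CbM+o(M)$. Apply the theorems to the rest of $J$, and let $b\downarrow0$. The constant in Theorem 2.1 comes from $G^B$ and does not depend on $b$.

Finally, let $\Gamma\le1$. If $m=1$, then $\gamma=\ln2>\varepsilon^2/2$. Otherwise $\gamma>m^2/2\ge\varepsilon^2/2$. ∎

## Appendix A: The background operator

This appendix proves Proposition 3.3.

### A.1 The good event

Let $P$ be the spectral projection onto $\{|T|>N^{2/3}\}$. Its diagonal entries are at most $p_0=2e^{-N^{1/3}/2}$.

We use the matrix Bernstein inequality [T12]. For independent centered self-adjoint $n\times n$ matrices with $\|X_j\|\le L$ and $\|\sum\mathbb EX_j^2\|\le v$,
$$\mathbb P\Big(\big\|\sum X_j\big\|\ge a\Big)\le2n\exp\Big(-\frac{a^2}{2v+2La/3}\Big).$$
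Let $\xi$ be an iid real field with $|\xi|\le N^4$. Applying the inequality to $X_x=(\xi(x)-\mathbb E\xi)P1_{\{x\}}P$, with $L=2N^4p_0$ and $v=4N^8p_0$, gives
$$\|P(\xi-\mathbb E\xi)P\|\le N^{-4}\quad\text{with probability at least }1-e^{-N^2}.\tag{A.1}$$

For $|z-E_0|\le C_0+1$, write $R=(W-z)^{-1}=\bar R+R^\circ$, where $\bar R=\mathbb ER$. Then $|R|\le2N^{-3/4}$. Expansion in $W/z$ gives
$$1/\bar R=1/\varepsilon-z+o(1),\qquad\mathbb E|R^\circ|^2\le CN^{-3}.$$

Let $\vartheta=1/\ln N$, and call a site *high* if $W>\vartheta\Gamma N/2$ there. Define $\mathcal W$ by three conditions:

- $|W|\le N^2$;
- no site has more than $\ln^3N$ high neighbors;
- for all the above $z$,
$$\|PR^\circ P\|\le CN^{-4},\qquad\|R^\circ P\|=\|PR^\circ\|\le CN^{-3/2}.\tag{A.2}$$

By union bounds, the first two conditions fail with probability at most $e^{-cN\ln N}$. For (A.2), apply (A.1) to $\operatorname{Re}R$, $\operatorname{Im}R$ and $|R^\circ|^2$ on an $N^{-4}$-net of values of $z$.

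### A.2 The bands

Let $f=(\Gamma T+W-z)\psi$, $\psi_1=P\psi$ and $\psi_2=\psi-\psi_1$. Then $\psi=R(f-\Gamma T\psi)$.

Apply $1-P$ to this equation. Since $\|RT\psi_2\|\le2N^{-1/12}\|\psi_2\|$, (A.2) gives
$$\|\psi_2\|\le CN^{-3/4}\|f\|+CN^{-1/2}\|\psi_1\| .$$
Applying $\bar R^{-1}P$ instead gives
$$(\Gamma T+1/\bar R)\psi_1=Pf+\bar R^{-1}PR^\circ\big(f-\Gamma T\psi_1-\Gamma T\psi_2\big).$$
The last term has norm at most
$$C\big(N^{-1/2}\|f\|+N^{-2}\|\psi_1\|+N^{1/6}\|\psi_2\|\big)=o(\|f\|+\|\psi_1\|).$$
If $\operatorname{dist}(z,\mathcal B)\ge b/4$, it follows that $\|\psi\|\le C\|f\|$ and $\psi=(\Gamma T+1/\varepsilon-z)^{-1}f+o(\|f\|)$. This proves part 1.

For part 3, (A.1) with $\xi=\min\{U^2,N^4\}$ gives $\|UP\|\le\sqrt{2N}$ with the stated probability. For an eigenfunction, $(\Gamma T-E_i)P\psi_i=-PU\psi_i$, so $\|(P-P')\psi_i\|\le CN^{-1/4}$. Moreover,
$$(U-E_i)(1-P)\psi_i=-\Gamma T(1-P)\psi_i+(PU-UP)\psi_i$$
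has norm $O(N^{2/3})$. Hence $\|1_{\mathcal R^c}(1-P)\psi_i\|=O(N^{-1/12})$, and part 3 follows.

### A.3 A Combes–Thomas estimate

Let $n_0$ be the first $j$ with $2\lambda_j>(m-\vartheta)N$. Put
$$\alpha_j=\min\Big\{\ln\ln N,\ \operatorname{arcosh}\frac{(m-\vartheta)N}{2\lambda_j}\Big\},\qquad F(n)=\sum_{j<n\wedge n_0}\alpha_j .$$
These are Riemann sums, and $F(n)=NA(n/N)+o(N)$ uniformly in $n$.

Let $\Lambda$ be the ball of radius $n_0$ about $x$, and let $T_F$ be the restriction of $e^{F_x}Te^{-F_x}$ to $\Lambda$. Then
$$\|\operatorname{Re}T_F\|\le2\max_{j<n_0}\lambda_j\cosh\alpha_j\le(m-\vartheta)N .$$

Remove from $T_F$ all bonds that touch a high site. By the Schur test, this changes $T_F$ by at most $C\sqrt N\ln^3N$ in norm. After the removal, $z-\Gamma T_F-W$ is a direct sum of two parts:

- on the high sites it is diagonal, with entries of modulus at least $N^{3/4}/2$;
- on the other sites its real part is at least $\vartheta\Gamma N/3$, because $\varepsilon\ge\Gamma m$.

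The inverse thus has norm $O(N^{-3/4})$. By the Neumann series this persists when the bonds are restored. So the resolvent $t^\Lambda$ of the restriction of $\Gamma T+W$ to $\Lambda$ satisfies $\|e^{F_x}t^\Lambda e^{-F_x}\|\le1$.

Finally,
$$t=t^\Lambda-\Gamma\,t\,1_{\Lambda^c}T\,t^\Lambda+t\,1_{\Lambda^c}.$$
The function $F_x$ takes its maximal value on $\Lambda^c$ and on the outermost sphere of $\Lambda$. Since $\|t\|\le C$ by part 1, each of the three terms has norm at most $CN$ after conjugation by $e^{F_x}$. This proves part 2. ∎

## Appendix B: A sampling inequality

The proof of Lemma 6.3 uses Maurey's empirical method, as in work on subsampled Fourier matrices [RV08, HR17]. Lemma 4.4 takes the place of independent sampling.

Normalize $\|\psi\|_1=1$, so that $|\kappa\psi|\le1$. Fix $a=2^{-j}$ with $0\le j\le N$, and put $n=64N/a^2$. Draw $y_1,\dots,y_n$ independently from the distribution $|\psi|$, and let
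$$g=\frac1n\sum_{l=1}^n\operatorname{sgn}\psi(y_l)\,\kappa\delta_{y_l}.$$
By Hoeffding's inequality and a union bound over $Q$, some outcome satisfies $\|g-\kappa\psi\|_\infty\le a/4$. For that outcome,
$$\{|\kappa\psi|\ge a\}\subset\{|g|\ge3a/4\}\subset\{|\kappa\psi|\ge a/2\}.$$
As $\psi$ varies, the middle set ranges over a deterministic family with at most $2^{(N+1)n}$ members. Lemma 4.4 therefore gives, for all $I$ and $\psi$ at once,
$$a^2\,\big|\Omega_I\cap\{|\kappa\psi|\ge a\}\big|\lesssim qw\,a^2\,\big|\{|\kappa\psi|\ge a/2\}\big|+1\lesssim qw\|\kappa\psi\|^2+1 .$$
Sum over the $N+1$ values of $a$. The sites with $|\kappa\psi|<2^{-N}$ contribute less than 1. ∎
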